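\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{\sc Theorem}[section]
\newtheorem{Corollary}[Theorem]{\sc Corollary}
\newtheorem{Proposition}[Theorem]{\sc Proposition}
\newtheorem{Lemma}[Theorem]{\sc Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\bB}{{\mathbf B}}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\BPF}{BPF}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\title{Basepoint free curves and the movable cone}
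\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that on every smooth complex projective variety the movable
cone of curves equals the basepoint free cone of Fulger and Lehmann.
More precisely, a multiple of each rational class in the interior of
the movable cone is represented by a family of smooth connected curves
whose general member misses any given closed subset of codimension
two. The curves are complete intersections on a small compactification
of the blow-up of a big open subset along a smooth curve. As
applications, we show that pseudoeffectivity can be deduced from
degrees on complete curves in any big open subset, and we determine
the rays spanned by curves that are ample in the sense of Ottem.
\end{abstract}

\section*{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n$.
Boucksom, Demailly, P\u{a}un and Peternell \cite{BDPP} proved that the
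dual of the pseudoeffective cone of $X$ is the movable cone
$\Mov_1(X)$. This closed cone is spanned by the images of complete
intersection curves on birational models $\pi:Y\to X$. Such curves
cover $X$, but they cannot be put in general position: each of them
meets the image of every exceptional divisor of $\pi$.

Fulger and Lehmann \cite[Section~5]{FL} introduced a cone of classes
that can be put in general position. A curve class is \emph{strongly
basepoint free} if it is the class of the general member of a family
of proper curves $\cC\to T$ with a flat morphism $\cC\to X$. These
classes span a closed cone $\BPF_1(X)\subseteq\Mov_1(X)$. The two
cones agree on surfaces. They also agree on Mori dream spaces, where
one can use complete intersections on small modifications. In general
the required modifications do not exist, and to our knowledge the
equality was open in every dimension $n\ge3$. Our main result
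establishes it.

\begin{Theorem}\label{main1}
Let $X$ be a smooth complex projective variety of dimension $n\ge2$,
and let $\alpha$ be a rational class in the interior of $\Mov_1(X)$.
Then there are an integer $m>0$, a smooth variety $T$ and a closed
subvariety $\cC\subset X\times T$ such that
\begin{enumerate}
\item $\cC\to T$ is smooth, and its fibers are connected curves of
class $m\alpha$;
\item $\cC\to X$ is flat.
\end{enumerate}
In particular, any given closed subset of codimension at least two
is disjoint from the general fiber, and $\BPF_1(X)=\Mov_1(X)$.
\end{Theorem}

This is special to curves: for divisors, the basepoint free cone is
the nef cone, which is usually smaller than the movable cone.
By duality we obtain the following form of the theorem of \cite{BDPP}.

\begin{Corollary}\label{main-cor}
Let $U$ be a big open subset of a smooth complex projective variety
$X$. An $\RR$-divisor on $X$ that has non-negative degree on all
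complete curves contained in $U$ is pseudoeffective.
\end{Corollary}

Lehmann and Xiao \cite{LX} showed that the rays spanned by irreducible
members of covering families are dense in $\Mov_1(X)$. The closest
earlier result is due to Wu \cite[Theorem~1.4]{Wu}: every movable
class is a limit of rescaled classes of smooth curves with ample
normal bundle that avoid a prescribed \emph{finite} set. Basepoint
freeness requires avoiding subsets of codimension two, and these
include the non-nef loci of movable divisors. We deal with these loci
by showing that the missing small modifications exist after blowing up
a suitable curve.

\begin{Theorem}\label{main2}
Let $X$ and $\alpha$ be as in Theorem~\ref{main1}, with $n\ge3$.
There are a big open subset $U\subseteq X$, a smooth closed curve
$Z\subset U$ (possibly disconnected or empty), and a normal projective
variety $\overline X$ containing $\Bl_ZU$ as a big open subset, with
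the following property. For some very ample divisor $\overline L$ on
$\overline X$, the intersection of $n-1$ general members of
$|\overline L|$ maps isomorphically onto a curve in $X$ whose class is
a positive integral multiple of $\alpha$.
\end{Theorem}

Recall that a smooth curve $\Gamma\subset X$ is \emph{ample} in the
sense of Ottem if and only if its normal bundle is ample and
$X\setminus\Gamma$ has cohomological dimension $n-2$
\cite[Theorem~5.4]{Ot1}. Ottem proved that the class of such a curve
is interior to $\Mov_1(X)$ (see \cite[Theorem~2]{Ot2} and
\cite[Corollary~5.6]{Ot1}). Theorem~\ref{main2} gives the converse,
and hence a counterpart for curves of Kleiman's description of the
ample cone.

\begin{Theorem}\label{main3}
A rational curve class on a smooth complex projective variety $X$ of
dimension $n\ge2$ lies in the interior of $\Mov_1(X)$ if and only if
some positive multiple of it is the class of a smooth connected ample
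curve.
\end{Theorem}

Let us describe the proof. We approximate $\alpha$ by a complete
intersection curve $\Gamma$ on a model $Y$ with exceptional divisor
$E$. Through each point of $\Gamma\cap E$ we draw an auxiliary curve
that meets $E$ nowhere else. If the equations of $\Gamma$ can be made
to vanish on these curves without being changed on $E$, then the
residual curve, in the sense of liaison, is disjoint from $E$. The
total degree of the auxiliary curves is controlled by
$K_{Y/X}\cdot\Gamma$. This is small for the special Fujita
approximations of Trusiani \cite{Tr}, whose existence had been
conjectured by C.~Li. One application of this idea produces a nef
divisor that contracts $E$ numerically. In characteristic zero,
semiampleness is obstructed on the thickenings of $E$, as in Keel's
examples \cite{Ke}. A second application, with prescribed jets, removes
the obstruction.

In Section~1 we collect facts on volumes and on generic curves.
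Section~2 contains the construction of the auxiliary curves and an
incidence bound for them. In Section~3 we prove the version of
Trusiani's theorem that we need. In Section~4 we contract $E$, and in
Section~5 we deduce the theorems above.

\subsection*{Notation}

An open subset of a normal variety is \emph{big} if its complement has
codimension at least two. We write $\bB$, $\bB_+$ and $\bB_-$ for the
stable, augmented and restricted base loci \cite{ELMNP}.

On a surface the interior of $\Mov_1(X)$ is the ample cone, and
Theorems~\ref{main1} and~\ref{main3} follow from Bertini's theorem.
So we fix a smooth complex projective variety $X$ of dimension
$n\ge3$. We also fix a very ample divisor $H$ with $H-K_X$ ample, and
a finite morphism $f:X\to\PP^n$ given by sections of $H$.

A \emph{model} is a birational morphism $\pi:Y\to X$ with $Y$ smooth
and projective. Its exceptional locus $\Exc(Y)$ is a divisor. We use
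the letter $\pi$ for every model, and we omit pullbacks of divisors
from the notation. A \emph{pair} $(Y,E)$ consists of a model and a
reduced divisor $E\subseteq\Exc(Y)$.

If $\sigma:\widetilde Y\to Y$ is the blow-up of a smooth curve $Z$,
with exceptional divisor $F$, then for every $\QQ$-divisor $G$ on $Y$
\begin{equation}\label{push}
\sigma_*(G-F)^{n-1}=G^{n-1}-[Z].
\end{equation}

\section{Preliminaries}

\subsection{Volumes}

By \cite[Theorem~A]{BFJ} the volume is a $C^1$ function on the big
cone of $X$. Its differential at $M$ is $n\langle M^{n-1}\rangle$,
where $\langle M^{n-1}\rangle\in N_1(X)_\RR$ is the positive
intersection product. The next lemma uses the variational description
of movable classes from \cite{LX}.

\begin{Lemma}\label{choice-of-M}
Let $\alpha$ be interior to $\Mov_1(X)$, and let
$\Omega\subset N_1(X)_\RR$ be an open set whose closure contains
$\alpha$. There is a rational $\eta>0$ such that every neighborhood of
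$\alpha$ contains a class $\langle M^{n-1}\rangle\in\Omega$, where $M$
is a big $\QQ$-divisor and $\bB(M-\eta H)$ has codimension at least
two.
\end{Lemma}

\begin{proof}
Let $\beta$ be interior to $\Mov_1(X)$. The pseudoeffective classes
$M$ with $M\cdot\beta=1$ form a compact set. A class $M$ of maximal
volume in this set is big, and it satisfies
$\langle M^{n-1}\rangle=\vol(M)\beta$ by the Lagrange multiplier rule.
Apply this to a sequence $\beta_j\in\Omega$ converging to $\alpha$.
The maximizers are bounded and their volumes are bounded away from
zero. After rescaling and passing to a subsequence, we get big classes
$M_j$ converging to a big class $M_\infty$, with
$\langle M_j^{n-1}\rangle=\beta_j$ and
$\langle M_\infty^{n-1}\rangle=\alpha$.

Let $\mathcal U$ be the open set of big classes $M$ such that
$\langle M^{n-1}\rangle$ is interior to $\Mov_1(X)$. Let
$M\in\mathcal U$ be rational and let $D$ be a prime divisor. Then
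$\vol(M-tD)<\vol(M)$ for small $t>0$, so the asymptotic multiplicity
of $M$ along $D$ vanishes. By \cite[Theorem~B]{ELMNP}, $\bB_-(M)$
contains no divisor. Since $\bB(M)\subseteq\bB_-(M-sH)$ for small
rational $s>0$, the same holds for $\bB(M)$. Now choose $\eta$ with
$M_\infty-\eta H\in\mathcal U$, and take $M$ rational and close to
$M_j$ for $j\gg0$.
\end{proof}

\begin{Lemma}\label{convergence}
Let $M$ be big, and let $P_j$ be nef $\QQ$-divisors on models $Y_j$
such that $\pi_*P_j\to M$ and $P_j^n\to\vol(M)$. Then
$\pi_*P_j^{n-1}\to\langle M^{n-1}\rangle$.
\end{Lemma}

\begin{proof}
For an ample divisor $H'$ on $X$ and a rational $s>0$ we have
\[
\vol(\pi_*P_j\pm sH')\ge\vol(P_j\pm sH')
\ge P_j^n\pm ns\,P_j^{n-1}\cdot H'.
\]
For the minus sign the second inequality is Siu's
\cite[Theorem~2.2.15]{Laz}. Letting $j\to\infty$ and then $s\to0$
gives $P_j^{n-1}\cdot H'\to\langle M^{n-1}\rangle\cdot H'$.
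\end{proof}

\subsection{Positivity off a divisor}

\begin{Definition}
Let $(Y,E)$ be a pair. A $\QQ$-divisor $G$ on $Y$ is \emph{positive
off $E$} if there is an ample $\QQ$-divisor $B$ such that
$G\cdot C\ge B\cdot C$ for all irreducible curves $C\not\subset E$.
\end{Definition}

This property is preserved by adding a nef divisor. It is also
preserved by pullback to a higher model that is isomorphic to $Y$ over
$Y\setminus E$, if $E$ is replaced by its preimage. Indeed, the
pullback of $B$ is the sum of an ample divisor and an effective
divisor lying over $E$.

\begin{Lemma}\label{nef}
If $G$ is positive off $E$ and $G|_E$ is nef, then $G$ is nef and big,
and $\bB_+(G)\subseteq E$.
\end{Lemma}

\begin{proof}
Clearly $G$ is nef, and its Seshadri constant at any point outside $E$
is positive. So $G^{\dim V}\cdot V>0$ for every subvariety
$V\not\subset E$ of positive dimension \cite[Proposition~5.1.9]{Laz}.
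We conclude by Nakamaye's theorem \cite[Theorem~10.3.5]{Laz}.
\end{proof}

\subsection{Generic curves}

Fix a countable subfield of $\CC$ over which $X$, $H$ and $f$ are
defined. A \emph{small field} is a countable algebraically closed
subfield of $\CC$ containing it. An element of a vector space defined
over a small field $k$ is \emph{generic over $k$} if its coordinates
are algebraically independent over $k$.

\begin{Definition}
Let $Y$ be a model defined over a small field $k$. An irreducible
curve in $Y$ is \emph{$k$-generic} if it is disjoint from all closed
subsets of codimension at least two that are defined over $k$. Smooth
irreducible curves $Z_1,\dots,Z_N\subset Y$ are \emph{independent over
$k$} if for each $j$ there is a small field $k_j\supseteq k$ such that
$Z_j$ is $k_j$-generic and all $Z_i$ with $i\ne j$ are defined over
$k_j$.
\end{Definition}

A $k$-generic curve does not lie in a divisor $D$ defined over $k$,
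since it would then meet the intersection of $D$ with every ample
divisor. Independent curves are pairwise disjoint because $n\ge3$.

\section{Auxiliary curves}

\subsection{An incidence bound}

For a curve $Z$ and an irreducible curve $C\not\subset Z$ in a model,
let $i(C,Z)$ be the length of the scheme-theoretic preimage of $Z$ in
the normalization of $C$. Set
\[
\lambda(\Delta):=\bigl\lceil(2\,n!\,\Delta)^{1/(n-1)}\bigr\rceil .
\]
The proof of the next lemma starts, as in the polynomial method of
incidence geometry, with a hypersurface of low degree through the
given curves. It is essential that the bound does not depend on the
model.

\begin{Lemma}\label{incidence}
Let $Z_1,\dots,Z_N$ be independent curves in a model $Y$. Let $Z$ be
their union and put $\delta=\max_jH\cdot Z_j$. Then every irreducible
curve $C\not\subset Z\cup\Exc(Y)$ satisfies
\[
i(C,Z)\le\bigl(\lambda(H\cdot Z)+2\delta\bigr)\,H\cdot C.
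\]
\end{Lemma}

\begin{proof}
In the embedding given by $H$, the curve $\pi(Z_j)$ is cut out
set-theoretically by cones of degree at most $\delta$. One of them
does not contain $\pi(C)$, so
\begin{equation}\label{single}
i(C,Z_j)\le\delta\,H\cdot C\qquad\text{for all }j.
\end{equation}
Put $g=f\pi:Y\to\PP^n$ and $\lambda=\lambda(H\cdot Z)$. By
\eqref{single}, it suffices to find a form of degree at most $\lambda$
that does not vanish identically on $g(C)$ and vanishes on all but at
most two of the curves $g(Z_i)$. We may assume that $C$ meets some
$Z_j$.

We claim that $g(C)$ lies in at most one irreducible hypersurface
defined over $k_j$. Suppose it lies in two, $D$ and $D'$, and let $V$
be a component of $g^{-1}(D\cap D')$ containing $C$. Since $g$ is
quasi-finite outside $\Exc(Y)$, we have $\dim V\le n-2$. But $V$ is
defined over $k_j$ and meets $Z_j$, a contradiction.

Vanishing on $g(Z_i)$ imposes at most $\lambda H\cdot Z_i+1$
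conditions on forms of degree $\lambda$, and
\[
\sum_i(\lambda H\cdot Z_i+1)\le2\lambda\,H\cdot Z
\le\frac{\lambda^n}{n!}<\binom{\lambda+n}{n}.
\]
So there is a reduced hypersurface $D$ of degree at most $\lambda$,
defined over $k_j$, that contains $g(Z_i)$ for all $i\ne j$. We are
done unless some component $D_1$ of $D$ contains $g(C)$. By the claim
this component is unique. Let $S$ be the set of indices $i\ne j$ with
$g(Z_i)\subset D_1$. If $S$ is empty, we use $D-D_1$.

Otherwise choose $q\in S$, and consider the space of forms of degree
$\deg D_1$ vanishing on $g(Z_i)$ for all $i\in S\setminus\{q\}$. It is
defined over $k_q$ and also over $k_j$. If it were one-dimensional,
then $Z_q$ would lie in the divisor $g^{-1}(D_1)$ defined over $k_q$,
which is impossible. So it contains the equation of a hypersurface
$D_1'\ne D_1$ defined over $k_j$. For degree reasons $D_1$ is not a
component of $D_1'$, so $g(C)\not\subset D_1'$ by the claim. Then
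$D-D_1+D_1'$ contains $g(Z_i)$ for $i\ne j,q$ and does not contain
$g(C)$.
\end{proof}

\begin{Definition}
Let $(Y,E)$ be a pair and let $\kappa\ge0$ be rational. A smooth,
possibly disconnected, curve $Z\subset Y$ is \emph{$\kappa$-sparse} if
\begin{enumerate}
\item $Z$ meets $\Exc(Y)$ transversally, and only at smooth points of
$\Exc(Y)$ that lie on $E$;
\item each component of $Z$ has $H$-degree at most $\kappa$;
\item $i(C,Z)\le\kappa\,H\cdot C$ for all irreducible curves
$C\not\subset Z\cup\Exc(Y)$.
\end{enumerate}
\end{Definition}

For such $Z$ we write $\widetilde Y=\Bl_ZY$. We denote by $F$ the
exceptional divisor and by $\widetilde E$ the preimage of $E$. By
transversality, $\widetilde E$ is the blow-up of $E$ at the points of
$Z\cap E$.

\begin{Lemma}\label{blow-up}
If $Z$ is $\kappa$-sparse and $G-\kappa H$ is positive off $E$, then
$G-F$ is positive off $\widetilde E$.
\end{Lemma}

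\begin{proof}
Let $C\not\subset\widetilde E$ be an irreducible curve in
$\widetilde Y$, with image $C'$ in $Y$. We first check that
$(\kappa H-F)\cdot C\ge0$. If $C'$ is a point, then $F\cdot C<0$. If
$C'$ is a curve in $\Exc(Y)$, then it is disjoint from $Z$ by (1).
Suppose $C'$ is a component of $Z$. The cones over $\pi(C')$ have
degree at most $\kappa$ and generate the ideal of $\pi(C')$ at a
general point, so $F\cdot C\le\kappa H\cdot C$. In the remaining case
$F\cdot C=i(C',Z)$, and we use (3).

Let $B$ be an ample divisor witnessing the assumption, and choose a
rational $\theta\in(0,1)$ such that $B-\theta F$ is ample. Then
\[
(G-F)-(B-\theta F)
=(G-\kappa H-B)+\theta\kappa H+(1-\theta)(\kappa H-F),
\]
and each term on the right has non-negative degree on $C$.
\end{proof}

\subsection{Curves with one boundary point}

For each model $Y$ we fix an integer $c_Y$ such that
$\Exc(Y)\cdot C\le c_YH\cdot C$ for all irreducible curves
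$C\not\subset\Exc(Y)$. It exists because there is an effective
exceptional divisor $R\ge\Exc(Y)$ with $-R$ ample over $X$
\cite[Lemma~2.62]{KM}. Put
\[
c_0:=3n\,2^{n-1}H^n .
\]

\begin{Proposition}\label{attach}
Let $(Y,E)$ be a pair, $k$ a small field and $r\ge1$ an integer. Let
$\Gamma\subset Y$ be a smooth curve meeting $E$ transversally at
points $p_1,\dots,p_N$, all of them smooth points of $\Exc(Y)$. Let
$a_j\ge1$ be the multiplicity of $K_{Y/X}$ at $p_j$. Then there is a
disjoint union $Z$ of smooth irreducible curves $Z_1,\dots,Z_N$ such
that
\begin{enumerate}
\item $Z_j\cap\Exc(Y)=\{p_j\}$, and $Z_j$ and $\Gamma$ have the same
subscheme of length $r$ supported at $p_j$;
\item $H\cdot Z_j\le c_0(r+a_j)$;
\item no $\pi(Z_j)$ lies in a proper closed subset of $X$ defined over
$k$;
\item $Z$ is $\kappa$-sparse for
$\kappa=\lambda(H\cdot Z)+2\max_jH\cdot Z_j+rc_Y$.
\end{enumerate}
\end{Proposition}

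\begin{proof}
Enlarge $k$ so that all the data are defined over it. Fix $j$, and
write $p=p_j$ and $a=a_j$. Choose local parameters
$x=(x_1,\dots,x_{n-1})$ and $t$ at $p$, defined over $k$, such that
$\Gamma=\{x=0\}$ and $E=\{t=0\}$. Let $u_j\in\CC^{n-1}$ be generic
over $k$, and let $\gamma$ be the formal arc $x=t^ru_j$. Put
$b=r+1+a$ and $l=b+a$.

Every arc $\beta$ in $X$ with $\beta\equiv\pi\gamma\bmod t^l$ lifts to
an arc $\gamma'\equiv\gamma\bmod t^b$. This is the usual form of
Hensel's lemma for arcs (cf.\ \cite[Lemma~3.4]{DL}). Indeed, the
determinant of the Jacobian matrix $J$ of $\pi$ has order $a$ along
$\gamma$. Write $\beta=\pi\gamma+t^lw$ and $\gamma'=\gamma+t^bv$. The
equation $\pi\gamma'=\beta$ becomes
\[
v+t^{b-a}(t^aJ^{-1})\Phi(v)=(t^aJ^{-1})w,
\]
where $\Phi$ collects the terms of order at least two. Since $b>a$, it
can be solved by iteration.

Let $\xi\subset X\times\PP^1$ be the graph of $\pi\gamma$ modulo
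$t^l$. It is a curvilinear scheme supported at $o=(\pi(p),0)$. In
suitable homogeneous coordinates $z_i$ on $X$, it is cut out by the
equations $t^lz_i=0$ and $z_i=q_i(t)z_0$, where $\deg q_i<l$. So
$\cI_\xi\otimes(\cO(H)\boxtimes\cO(l))$ is globally generated.
Consequently, the space
\[
V_j=H^0\bigl(\cI_\xi\otimes(\cO(2H)\boxtimes\cO(l+1))\bigr)
\]
generates $\cI_\xi$ and separates subschemes of length two away from
$o$. It is defined over $k'=\overline{k(u_j)}$. Let $Z_j'$ be the zero
scheme of an element $v_j\in V_j^{\oplus n}$ that is generic over
$k'$.

By Bertini's theorem $Z_j'$ is a smooth curve away from $o$. It is
smooth at $o$ because $\xi$ is curvilinear, and it is connected
because it is a complete intersection of ample divisors. If
$W\subset X$ is closed, of codimension at least two and defined over
$k'$, then $\dim(W\times\PP^1)<n$. Therefore
\begin{equation}\label{avoid}
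(Z_j'\setminus\{o\})\cap(W\times\PP^1)=\emptyset .
\end{equation}
The subschemes of length two in the fibers of $X\times\PP^1\to X$ form
a family of dimension $n+2<2n$. So $Z_j'\setminus\{o\}$ contains none
of them.

Lift $Z_j'\to X$ to a morphism $Z_j'\to Y$. By \eqref{avoid} for
$W=\pi(\Exc(Y))$, only $o$ is mapped to $\Exc(Y)$. At $o$ the lift
agrees with $\gamma$ modulo $t^b$, so it is transversal to $E$. Hence
it is a closed immersion. Its image $Z_j$ satisfies (1). It satisfies
(2) because
\[
H\cdot Z_j=n2^{n-1}(l+1)H^n
\quad\hbox{and}\quad l+1=r+2a+2\le3(r+a).
\]

We make these choices for all $j$ so that the coordinates of all the
$u_j$ and $v_j$ are algebraically independent over $k$. Let $Y^+\to Y$
be obtained by blowing up, $r$ times for each $j$, the point over
$p_j$ on the strict transform of $\Gamma$. This model is defined over
$k$. The strict transform $Z_j^+$ meets the last exceptional divisor
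over $p_j$ at the point $x/t^r=u_j$. Let $k_j$ be the small field
generated over $k$ by the $u_i$ and $v_i$ with $i\ne j$. Over $k_j$
the above point is a generic point of that divisor, and \eqref{avoid}
holds for all $W$ defined over $k_j$. So $Z_j^+$ is $k_j$-generic.
Thus $Z_1^+,\dots,Z_N^+$ are independent over $k$. This proves (3) and
shows that the $Z_j$ are disjoint.

Finally, $\cI_Z\cO_{Y^+}=\cI_{Z^+}(-\Theta)$, where $\Theta$ is the
sum of the total transforms of all the exceptional divisors of
$Y^+\to Y$. Each of these is at most the pullback of $E$, so
$\Theta\le rE$. For an irreducible curve
$C\not\subset Z\cup\Exc(Y)$ with strict transform $C^+$, we get
\[
i(C,Z)=i(C^+,Z^+)+\Theta\cdot C^+\le i(C^+,Z^+)+rc_YH\cdot C.
\]
So (4) follows from Lemma~\ref{incidence} applied on $Y^+$.
\end{proof}

\section{Special Fujita approximations}

Approximations satisfying (1) and (2) below were constructed by
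Trusiani \cite{Tr}. We also need (3), so we include a proof.

\begin{Proposition}\label{Fujita}
Let $M$ be a big $\QQ$-divisor on $X$, and let $\eta>0$ be a rational
number such that $\bB(M-\eta H)$ has codimension at least two. Fix a
norm on $N_1(X)_\RR$. For every $\varepsilon>0$ there are a model $Y$
and an ample $\QQ$-divisor $A$ on $Y$ such that
\begin{enumerate}
\item $\|\pi_*A^{n-1}-\langle M^{n-1}\rangle\|<\varepsilon$;
\item $K_{Y/X}\cdot A^{n-1}<\varepsilon$;
\item $A-\eta H$ is positive off $\Exc(Y)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Put $v=\vol(M)$ and $h=\langle M^{n-1}\rangle\cdot H$, and let
$\tau>0$ be a small rational number. For sufficiently divisible $m$,
resolve $|mM|$ and $|m(M-\eta H)|$ on a model $Y_0$. This gives
\[
M\sim_\QQ A_0+N_0,\qquad M-\eta H\sim_\QQ A_1+N_1,
\]
where $A_0$ and $A_1$ are semiample and $0\le N_0\le N_1$ are
exceptional. By \cite[Theorem~11.4.11]{Laz} we may assume that
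$A_0^n\ge v-\tau^2$. Consider the big divisor
\[
D=A_0+\tau(K_{Y_0/X}+H)
=\tau\bigl(K_{Y_0}+\tau^{-1}A_0+H-K_X\bigr).
\]
Since $\tau^{-1}A_0+H-K_X$ is semiample, $D$ is $\QQ$-linearly
equivalent to a multiple of the log canonical divisor of a klt pair.
By \cite[Theorem~1.2]{BCHM} this pair has a log canonical model
$Y^c$, and $Y_0\dashrightarrow Y^c$ is a birational contraction.

On a common resolution $Y$ write $D=P+N$, where $P$ is the pullback of
an ample divisor on $Y^c$ and $N\ge0$ is exceptional over $Y^c$. The
divisor $K_{Y/Y_0}$ is also exceptional over $Y^c$. Hence
\begin{equation}\label{entropy}
\tau\,P^{n-1}\cdot K_{Y/X}
=P^n-P^{n-1}\cdot A_0-\tau\,P^{n-1}\cdot H .
\end{equation}
We have $D\sim_\QQ A_1+(\eta+\tau)H+R$, where
$R=N_1-N_0+\tau K_{Y_0/X}$ is effective and exceptional over $X$.
Every effective $\QQ$-divisor on $Y$ that is $\QQ$-linearly equivalent
to $D$ contains $N$. So $N\le R$, and
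\begin{equation}\label{slack}
P-\eta H\sim_\QQ A_1+\tau H+(R-N)
\end{equation}
has non-negative degree on curves not contained in $\Exc(Y)$.
Moreover, $\pi_*P\sim_\QQ M+\tau H$.

Put $x=P^n=\vol(D)$ and $y=A_0^n$. As $\tau\to0$,
\[
v-\tau^2\le y\le x\le\vol(M+\tau H)=v+n\tau h+o(\tau).
\]
By Lemma~\ref{convergence}, $\pi_*P^{n-1}\to\langle M^{n-1}\rangle$,
and in particular $P^{n-1}\cdot H\to h$. The Khovanskii--Teissier
inequality gives
\[
P^n-P^{n-1}\cdot A_0\le x\bigl(1-(y/x)^{1/n}\bigr)
\le\frac{x(x-y)}{ny}\le\tau h+o(\tau).
\]
So \eqref{entropy} shows that $P^{n-1}\cdot K_{Y/X}\to0$. Fix $\tau$
such that $P$ satisfies (1) and (2), and let $A$ be the sum of $P$ and
a sufficiently small ample $\QQ$-divisor. Then (3) follows from
\eqref{slack}.
\end{proof}

\section{Contraction of the boundary}

\begin{Definition}
Let $k$ be a small field. A pair $(Y,E)$ is \emph{$k$-simple} if
$E=\pi^{-1}(\pi(E))$ and $Y\setminus E\to X\setminus\pi(E)$ is the
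blow-up of a smooth closed curve, no component of which lies in a
proper closed subset of $X$ defined over $k$. The curve may be empty.
\end{Definition}

The pair $(Y,\Exc(Y))$ is $k$-simple. The property is preserved by
blowing up a curve given by Proposition~\ref{attach}, and by passing
to a higher model that is isomorphic to $Y$ over $Y\setminus E$.

Throughout this section $M$ and $\eta$ are as in
Proposition~\ref{Fujita}, $k$ is a small field, and $\Omega$ is an
open neighborhood of $\langle M^{n-1}\rangle$.

\subsection{Numerical contraction}

\begin{Proposition}\label{step1}
There are a $k$-simple pair $(Y,E)$ and a $\QQ$-divisor $L$ on $Y$
such that $\pi_*L^{n-1}\in\Omega$, the divisor $L-\frac34\eta H$ is
positive off $E$, and a positive multiple of $L|_E$ is the pullback of
$\cO(1)$ by a morphism $E\to\PP^{n-2}$.
\end{Proposition}

\begin{proof}
Take $Y$ and $A$ from Proposition~\ref{Fujita} for a small
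$\varepsilon$, and put $E=\Exc(Y)$. Let $d$ be large and divisible.
Let $\Gamma$ be the zero locus of general sections
$s_1,\dots,s_{n-1}$ of $dA$. Apply Proposition~\ref{attach} with
$r=1$. Then
\[
H\cdot Z\le2c_0\sum_ja_j=2c_0\,K_{Y/X}\cdot\Gamma
<2c_0\varepsilon d^{n-1}.
\]
The degrees of the individual curves $Z_j$ are bounded independently
of $d$. So $Z$ is $\kappa$-sparse with
\[
\kappa/d\le(4\,n!\,c_0\varepsilon)^{1/(n-1)}+O(1/d).
\]
Since $c_0$ and $\eta$ do not depend on $Y$, we can choose first
$\varepsilon$ and then $d$ so that $\kappa/d<\eta/4$.

Put $L=A-F/d$ on $\widetilde Y$. By Lemma~\ref{blow-up},
$L-\frac34\eta H$ is positive off $\widetilde E$. By \eqref{push},
$\pi_*L^{n-1}$ differs from $\pi_*A^{n-1}$ by an effective class of
$H$-degree less than $2c_0\varepsilon$. So it lies in $\Omega$ if
$\varepsilon$ is small. The sections $s_i|_E$ generate the ideal of
$\Gamma\cap E=Z\cap E$. Hence they induce $n-1$ sections generating
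$(dA-F)|_{\widetilde E}$, and $(\widetilde Y,\widetilde E)$ is the
required pair.
\end{proof}

\subsection{Semiampleness}

We next show that the order of the jets that we have to prescribe
stays bounded when the degree grows.

\begin{Lemma}\label{points}
Let $S$ be a projective variety of dimension $n-1$, with very ample
divisors $B$ and $B_0$. Let $D$ be the pullback of a very ample
divisor by a surjective morphism $\varphi:S\to S'$, where
$\nu:=\dim S'\le n-2$. Suppose that these data are defined over a
small field $k'$. Then there is an integer $q>0$ such that the
following holds for $e\gg0$. If $P$ is the zero set of an element of
$H^0(S,eD+B_0)^{\oplus(n-1)}$ that is generic over $k'$, then every
irreducible curve $C\subset S$ satisfies
\[
(n-1)\sum_{p\in P}\mult_pC\le\bigl((e-q)D+qB\bigr)\cdot C.
\]
\end{Lemma}

\begin{proof}
Put $h=h^0(S,eD+B_0)\ge n$. There are constants $c_1,c_2>0$ such that
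$|P|\le c_1e^\nu$ and $h\ge c_2e^\nu$. The set $P$ is the intersection
of $S\subseteq\PP^{h-1}$ with a generic linear subspace $\Lambda$ of
dimension $h-n$. We have $|P|\ge h-n+1$, and by the general position
theorem \cite[Chapter~III, \S1]{ACGH} any $h-n+1$ points of $P$ span
$\Lambda$. The Grassmannian of such subspaces has dimension
$(n-1)(h-n+1)$. Comparing transcendence degrees, we see that any
$h-n+1$ points of $P$ are algebraically independent generic points of
$S$ over $k'$. Since $h-n+1\ge h/n$, we can split $P$ into at most
$s:=\lceil nc_1/c_2\rceil$ sets of algebraically independent generic
points.

Put $e'=\lfloor e/(2ns)\rfloor$. The generic fiber of $\varphi$ has
positive dimension, so the rank of $\varphi_*\cO_S(uB)$ tends to
infinity with $u$. Hence we can fix $u>0$ such that
\[
h^0(S,e'D+uB)>c_1e^\nu\qquad\hbox{for }e\gg0.
\]
Let $P'$ be one of the sets above, and suppose that $C$ passes through
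$p\in P'$. Some nonzero section of $e'D+uB$ vanishes on
$P'\setminus\{p\}$ and is defined over the field generated over $k'$
by these points. It does not vanish at $p$, so it is nonzero on $C$.
Together with $\mult_pC\le B\cdot C$, this gives
\[
\sum_{p'\in P'}\mult_{p'}C\le\bigl(e'D+(u+1)B\bigr)\cdot C.
\]
Summing over the sets $P'$ proves the assertion with $q=(n-1)s(u+1)$,
for all large $e\ge2q$.
\end{proof}

\begin{Theorem}\label{step2}
There are a $k$-simple pair $(Y,E)$ and a semiample $\QQ$-divisor $L$
on $Y$ such that $\pi_*L^{n-1}\in\Omega$, the divisor
$L-\frac12\eta H$ is positive off $E$, and $L^{n-1}\cdot E=0$.
\end{Theorem}

\begin{proof}
Start with $(Y,E)$ and $L$ from Proposition~\ref{step1}. By
Lemma~\ref{nef}, $L$ is nef and $\bB(L-B')\subseteq E$ for a small
ample $\QQ$-divisor $B'$. Resolve the base ideal of a multiple of
$L-B'$ by blow-ups over $E$, and replace $E$ by its preimage. The
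conclusions of Proposition~\ref{step1} still hold, and now a multiple
$D=\ell L$ is a Cartier divisor with
\[
D\sim B+R,
\]
where $B$ is very ample and $R$ is effective with support $E$. We may
assume that on each component $E_i$ of $E$ the divisor $D$ is pulled
back from a very ample divisor on a variety of dimension at most
$n-2$.

Choose a very ample divisor $B_0$ such that $B_0-K_Y$ is ample and
such that, for all $e\ge0$ and all $i$, the divisor $G:=eD+B_0$ is
very ample and $H^1(Y,G-E_i)=0$. Since $D$ is nef, this is possible by
Kodaira vanishing and Castelnuovo--Mumford regularity. Let $\Gamma$ be
the zero locus of sections $s_1,\dots,s_{n-1}$ of $G$ that are jointly
generic over a small field of definition of all the data. Their
restrictions to each $E_i$ are again generic. Let $q$ be an integer
for which Lemma~\ref{points} holds on every $E_i$; its proof shows
that every sufficiently large $q$ works. Note that $q$ does not depend
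on $e$.

Apply Proposition~\ref{attach} to $\Gamma$, taking for $r$ the largest
coefficient of $qR$. We obtain a $\kappa$-sparse curve $Z$ with
\begin{equation}\label{jets}
Z\cap qR=\Gamma\cap qR\qquad\hbox{as schemes.}
\end{equation}
It has $G^{n-1}\cdot E=O(e^{n-2})$ components, and their degrees are
bounded independently of $e$. Thus
\[
H\cdot Z=O(e^{n-2})\qquad\hbox{and}\qquad\kappa=o(e).
\]

Consider the divisor
\[
Q:=G-qR-K_Y\sim(e-q)D+qB+(B_0-K_Y).
\]
For $e\gg0$ the divisor $Q-(n-1)\kappa H$ is positive off $E$. By
Lemma~\ref{blow-up} applied to $Q/(n-1)$, the divisor $Q-(n-1)F$ is
positive off $\widetilde E$. By Lemma~\ref{points} it is nef on
$\widetilde E$. So it is nef and big by Lemma~\ref{nef}. Since
$K_{\widetilde Y}=K_Y+(n-2)F$, the Kawamata--Viehweg vanishing theorem
gives
\[
H^1\bigl(Y,\cI_Z(G-qR)\bigr)
=H^1\bigl(\widetilde Y,K_{\widetilde Y}+Q-(n-1)F\bigr)=0 .
\]
No component of $Z$ lies in $E$, so the sequence
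\[
0\longrightarrow\cI_Z(G-qR)\longrightarrow\cI_Z(G)
\longrightarrow(\cI_Z\cO_{qR})(G)\longrightarrow0
\]
is exact. By \eqref{jets}, the restrictions $s_i|_{qR}$ are sections
of the last sheaf and generate it. They lift to $\cI_Z(G)$. The lifts
give $n-1$ sections of $G-F$ on $\widetilde Y$ with no common zero on
$\widetilde E$. In particular, $(G-F)|_{\widetilde E}$ is nef and
$(G-F)^{n-1}\cdot\widetilde E=0$.

Put $L'=(G-F)/(e\ell)$. Since $\kappa=o(e)$, Lemma~\ref{blow-up} shows
that $L'-\frac12\eta H$ is positive off $\widetilde E$ for $e\gg0$. By
Lemma~\ref{nef},
$\bB(L')\subseteq\bB_+(L')\subseteq\widetilde E$. As $G-F$ has no base
points on $\widetilde E$, the divisor $L'$ is semiample. Finally,
\eqref{push} shows that $\pi_*(L')^{n-1}\to\pi_*L^{n-1}$ as
$e\to\infty$. So $(\widetilde Y,\widetilde E)$ and $L'$ have the
required properties for $e\gg0$.
\end{proof}

\section{Basepoint free curves and ample curves}

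In this section $\alpha$ is a rational class in the interior of
$\Mov_1(X)$.

\subsection{Small compactifications}

The following statement contains Theorem~\ref{main2}.

\begin{Theorem}\label{exact}
Let $k$ be a small field. There are $U$, $Z$, $\overline X$ and
$\overline L$ as in Theorem~\ref{main2} such that the image in $X$ of
a very general complete intersection of $n-1$ members of
$|\overline L|$ is a smooth connected $k$-generic curve.
\end{Theorem}

\begin{proof}
Choose a basis $H_1,\dots,H_\rho$ of $N^1(X)_\QQ$ consisting of very
ample divisors. By the Hodge index theorem the classes
$\beta_i=H_i\cdot H^{n-2}$ form a basis of $N_1(X)_\QQ$. Let $\eta$ be
given by Lemma~\ref{choice-of-M} for the open set
$\Omega_0=\alpha+\sum_i\RR_{>0}\beta_i$, and put
\[
\Omega=\bigl\{\beta\in\Omega_0:\
2\,n!\,H\cdot(\beta-\alpha)<(\eta/2)^{n-1}\bigr\}.
\]
The same lemma provides $M$ with $\langle M^{n-1}\rangle\in\Omega$.
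Let $(Y,E)$ and $L$ be given by Theorem~\ref{step2}.

Let $\psi:Y\to\overline Y$ be the contraction defined by $L$. Since
$L$ is positive off $E$, all the contracted curves lie in $E$. So
$\psi$ identifies $Y\setminus E$ with $\overline Y\setminus\psi(E)$.
Since $L^{n-1}\cdot E=0$, the set $\psi(E)$ has codimension at least
two.

Write $\pi_*L^{n-1}=\alpha+\sum_ib_i\beta_i$ with $b_i\in\QQ_{>0}$.
Let $d$ be large and divisible. For each $i$ choose $d^{n-1}b_i$
complete intersection curves of type $(H_i,H,\dots,H)$ in $X$, with
all equations jointly generic over a small field containing $k$ over
which $Y$ and the $H_i$ are defined. These curves avoid
$\pi(\Exc(Y))$, and as curves in $Y$ they are independent. Let $Z'$ be
their union. By Lemma~\ref{incidence} and the definition of $\Omega$,
it is $\kappa$-sparse with $\kappa<d\eta/2$ for $d\gg0$.

By Lemmas~\ref{blow-up} and~\ref{nef}, the divisor $dL-F$ on
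$\widetilde Y=\Bl_{Z'}Y$ is nef and big, with augmented base locus in
$\widetilde E$. By \eqref{push},
\[
\pi_*(dL-F)^{n-1}=d^{n-1}\alpha .
\]
This divisor is the pullback of a Cartier divisor $L_0$ on the normal
projective variety $\overline X=\Bl_{\psi(Z')}\overline Y$. The top
self-intersection of $L_0$ is positive on every subvariety not
contained in $\psi(E)$. On $\psi(E)$, which is disjoint from the
center, $L_0$ is ample. So $L_0$ is ample by the Nakai--Moishezon
criterion. Let $\overline L$ be a very ample multiple of $L_0$.

The pair $(\widetilde Y,\widetilde E)$ is $k$-simple. So the big open
subset $V=\widetilde Y\setminus\widetilde E$ of $\overline X$ is the
blow-up of $U=X\setminus\pi(E)$ along a smooth curve $Z$. A general
complete intersection $\Gamma$ of $n-1$ members of $|\overline L|$ is
a smooth connected curve in $V$. The subschemes of length two in the
fibers of $V\to U$ form a family of dimension at most $1+2(n-2)$, and
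containing one of them imposes $2(n-1)$ conditions on $\Gamma$. So
$\Gamma\to X$ is a closed immersion. The class of its image is a
positive integral multiple of $\alpha$.

Finally, let $W\subset X$ be a closed subset of codimension at least
two defined over $k$. It meets $Z$ in finitely many points, so its
preimage in $V$ has codimension at least two. There are only countably
many such $W$, and hence a very general $\Gamma$ avoids all of them.
\end{proof}

\subsection{Proofs of the remaining statements}

\begin{proof}[Proof of Theorem~\ref{main1} and
Corollary~\ref{main-cor}]
Let $\Gamma\subset X$ be a $k$-generic curve of class $m\alpha$ given
by Theorem~\ref{exact}. Let $T$ be the smallest closed subvariety of
the Hilbert scheme of $X$ that is defined over $k$ and contains
$[\Gamma]$. Every nonempty open subset of $T$ defined over $k$
contains $[\Gamma]$. After shrinking, we may assume that $T$ is smooth
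and that the universal curve $\cC\to T$ is smooth with connected
fibers. Then $\cC$ is a variety. It dominates $X$, because $\Gamma$
lies in no divisor defined over $k$.

A torsion-free module over a discrete valuation ring is flat. So the
image of the non-flat locus of $\cC\to X$ is a constructible set
containing no point of codimension at most one. Its closure $W_0$ has
codimension at least two and is defined over $k$. Hence
$\Gamma\cap W_0=\emptyset$. Replacing $T$ by the nonempty open subset
of curves disjoint from $W_0$ makes $\cC\to X$ flat.

By flatness, the preimage in $\cC$ of any closed subset of codimension
at least two has dimension less than $\dim T$. So it misses the
general fiber. Since rational interior classes are dense in
$\Mov_1(X)$, we get $\BPF_1(X)=\Mov_1(X)$. A divisor as in
Corollary~\ref{main-cor} is therefore non-negative on $\Mov_1(X)$, so
it is pseudoeffective by \cite{BDPP}.
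\end{proof}

Recall that a connected closed subset of a variety is \emph{G3} if
every formal rational function along it comes from a rational
function. We use two classical facts. First, the preimage of a line
under a finite surjective morphism from a projective variety to
$\PP^n$ is G3 \cite[Theorems~2.7 and~3.3]{HM}. Second, if a closed
subset of $X$ is G3 and meets every divisor, then its complement has
cohomological dimension at most $n-2$; this is Speiser's theorem
\cite[Chapter~V, Corollary~2.2]{Ha}.

\begin{proof}[Proof of Theorem~\ref{main3}]
One implication is Ottem's result recalled in the introduction. For
the other, let $\Gamma\subset V\subseteq\overline X$ be as in the
proof of Theorem~\ref{exact}. The map
\[
\cO_\Gamma(\overline L)^{\oplus(n-1)}=N_{\Gamma/V}
\longrightarrow N_{\Gamma/X}
\]
is generically an isomorphism. As $\Gamma$ is a curve, it follows that
$N_{\Gamma/X}$ is ample.

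The curve $\Gamma$ is the preimage of a line under a finite morphism
$\overline X\to\PP^n$, so it is G3 in $\overline X$. The Jacobian of
$V\to X$ is not identically zero, so this morphism is injective on
completed local rings. Thus the field of formal rational functions on
$X$ along $\Gamma$ embeds over $\CC(X)$ into the corresponding field
for $V$, which is $\CC(X)$. So $\Gamma$ is G3 in $X$. It meets every
divisor, because its class is interior to $\Mov_1(X)$. Hence
$X\setminus\Gamma$ has cohomological dimension at most $n-2$. The
opposite inequality holds for every curve, so $\Gamma$ is ample.
\end{proof}

\begin{Remark}
The first assertion of Theorem~\ref{main1} does not extend to big
rational classes on the boundary of $\Mov_1(X)$, as Zariski's example
shows. Blow up twelve very general points of a smooth plane cubic, let
$h$ be the class of a line, and put $\alpha=4h-\sum E_i$. This class
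is nef and big. Its restriction to the strict transform of the cubic
has degree zero and is not torsion. So no multiple of $\alpha$ is
represented by an irreducible curve.
\end{Remark}

\end{document}
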